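\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}
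\DeclareMathOperator{\im}{im}

\begin{document}

\title[An infinite-rank summand bounding rational homology balls]{An infinite-rank summand of homology spheres that bound rational homology balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit infinite family of integer homology 3-spheres that bound rational homology 4-balls and form a basis of a direct summand of the homology cobordism group. In particular, $\ker(\Theta^3_\ZZ\to\Theta^3_\QQ)$, which was known to contain a copy of $\ZZ$, has a $\ZZ^\infty$ summand. The balls are built from the rational homology circle bounded by $0$-surgery on the figure-eight knot. To split off the summand, we extract new homomorphisms $\Theta^3_\ZZ\to\ZZ$ from involutive Heegaard Floer homology, using a theorem on tensor categories in characteristic two. These homomorphisms also show that the quotient of $\Theta^3_\ZZ$ by the Seifert fibered spheres has a $\ZZ^\infty$ summand.
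\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Problem 4.5 of Kirby's list \cite{kirby} asks which rational homology 3-spheres bound smooth rational homology 4-balls ($\QQ B^4$s). For integer homology spheres ($\ZZ S^3$s), the difference between bounding a $\QQ B^4$ and bounding an integer homology ball is measured by the kernel of the natural map
\[
\psi\colon\Theta^3_\ZZ\to\Theta^3_\QQ
\]
between the integer and rational homology cobordism groups. Fintushel-Stern \cite{fs} showed that $\Sigma(2,3,7)$ is a nonzero element of $\ker\psi$, and Akbulut-Larson \cite{al} and \c{S}avk \cite{savk} found infinite families of Brieskorn spheres with the same property. Simone \cite[Theorem 1.2]{simone} proved that $S^3_{-1}(K)$ bounds a $\QQ B^4$ whenever $K$ can be unknotted by changing one positive crossing, and that infinitely many twist knots give nonzero elements of $\ker\psi$ in this way.

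The Rohlin invariant shows that these classes are nonzero, but it does not tell them apart. As discussed in \cite[Remark 1.4]{simone} and in the survey \cite{survey}, the kernel contains a copy of $\ZZ$, and to our knowledge it has remained open whether it is any larger. The analogous kernel for knot concordance contains a $\ZZ^\infty$ subgroup, by work of Hom-Kang-Park-Stoffregen \cite{hkps}.

The families above come from the rational homology circle bounded by $0$-surgery on the figure-eight knot $4_1$. We use the same 4-manifold, through the following standard observation.

\begin{lem}\label{coblem}
For every knot $J\subset S^3$, the manifolds $S^3_1(J)$ and $S^3_1(J\#4_1)$ are $\ZZ[\frac12]$-homology cobordant.
\end{lem}

Write $T_{p,q}$ for the positive torus knot and $-K$ for the reversed mirror of $K$. For odd $n\ge3$, set
\[
J_n=-T_{2n,2n+1}\,\#-T_{2n,2n+1}\,\#\,T_{2n,4n+1},\qquad Y_n=S^3_1(J_n)\,\#-S^3_1(J_n\#4_1).
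\]

\begin{thm}\label{main}
Each $Y_n$ bounds a $\QQ B^4$, and in fact a $\ZZ[\frac12]$-homology ball. The classes $[Y_3],[Y_5],[Y_7],\ldots$ form a basis of a direct summand of $\Theta^3_\ZZ$. In particular, $\ker\psi$ has a direct summand isomorphic to $\ZZ^\infty$.
\end{thm}

\begin{remark}
The knots $J_n$ are taken from Hendricks-Hom-Stoffregen-Zemke \cite{hhsz1,hhsz2}. They computed the involutive knot Floer complex of $J_n$ up to local equivalence and used it to study $S^3_1(J_n\#T_{2,3})$. We rely on their computation and on their surgery formula.
\end{remark}

The linear independence of the $Y_n$ has a short proof (Proposition \ref{indep}). Splitting them off is harder. The $Y_n$ are trivial in the almost local equivalence group of Dai-Hom-Stoffregen-Truong, so the homomorphisms that give the $\ZZ^\infty$ summand of \cite{dhst} all vanish on them. We therefore construct new ones.

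\begin{thm}\label{homthm}
There are homomorphisms $g_n\colon\Theta^3_\ZZ\to\ZZ$, for $n\ge2$, such that:
\begin{enumerate}[(a)]
\item for each $Y$, only finitely many $g_n(Y)$ are nonzero;
\item $g_n(Y_m)=\delta_{nm}$ for every odd $m\ge3$;
\item each $g_n$ vanishes on the subgroup $\Theta_{SF}$ generated by the Seifert fibered $\ZZ S^3$s.
\end{enumerate}
\end{thm}

The main theorem of \cite{hhsz2} is that $\Theta^3_\ZZ/\Theta_{SF}$ contains a $\ZZ^\infty$ subgroup. Theorem \ref{homthm} strengthens this as well.

\begin{cor}\label{sfcor}
The $Y_n$ form a basis of a $\ZZ^\infty$ summand of $\Theta^3_\ZZ/\Theta_{SF}$.
\end{cor}

The $g_n$ come from a general algebraic result. Let $\FF$ be the field with two elements.

\begin{definition}
By a \emph{tensor category} we mean an additive, $\FF$-linear, rigid symmetric monoidal category with countably many objects and morphisms, in which $\End(\one)=\FF$. It need not be abelian. A morphism $f\colon X\to X'$ is \emph{negligible} if $\tr(gf)=0$ for all $g\colon X'\to X$. A \emph{realization} is an $\FF$-linear strong symmetric monoidal functor to the category of finite-dimensional $\ZZ$-graded vector spaces, with degree-preserving maps, over some field of characteristic two. For two realizations, possibly over different fields, we write $\cS\le\cR$ if $\dim\cS(X)_i\le\dim\cR(X)_i$ for all objects $X$ and all $i\in\ZZ$.
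\end{definition}

\begin{thm}\label{realthm}
For every realization $\cR$ of a tensor category, there is a realization $\cS\le\cR$ that sends every negligible morphism to zero.
\end{thm}

The closest result we know is due to Coulembier-Etingof-Ostrik \cite{ceo}: in characteristic two, semisimple symmetric tensor categories of moderate growth admit fiber functors to ungraded vector spaces. Our application depends on the grading and on the inequality $\cS\le\cR$, and our proof does not use their theorem.

\subsection{A remaining question}
Our argument does not compare the earlier examples with one another. In particular, it leaves the following part of \cite[Remark 1.4]{simone} unanswered.

\begin{question}
Do the homology spheres of \cite{al,savk,simone} generate a subgroup of $\ker\psi$ of rank greater than one?
\end{question}

\subsection{Organization}
Section \ref{spheres} contains the proof of Lemma \ref{coblem}, the computation of the local equivalence class of $Y_n$, and the proof of linear independence. In Section \ref{homs} we deduce Theorem \ref{homthm}, Theorem \ref{main}, and Corollary \ref{sfcor} from Theorem \ref{realthm}. That theorem is proved in Section \ref{realizations}, which is independent of the other sections.

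\section{Independent homology spheres bounding rational homology balls}\label{spheres}

We begin with the rational homology balls. The description of the rational homology circle as a mapping cylinder follows Kawauchi \cite{kawauchi}; see also \cite[Section 3]{simone}.

\medskip
\noindent\textbf{Lemma \ref{coblem}.} \textit{For every knot $J\subset S^3$, the manifolds $S^3_1(J)$ and $S^3_1(J\#4_1)$ are $\ZZ[\frac12]$-homology cobordant.}

\begin{proof}
Let $N$ be the nonorientable torus bundle with monodromy $A=\left[\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right]$. Its orientation double cover has monodromy $A^2=\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$, and so is $S^3_0(4_1)$. The mapping cylinder $W$ of this cover is an orientable 4-manifold with $\partial W=S^3_0(4_1)$ and $W\simeq N$. The map $A_*-1$ is invertible on $H_1(T^2)$ and equals $-2$ on $H_2(T^2)$. By the Wang sequence, $N\to S^1$ is a $\ZZ[\frac12]$-homology equivalence. The core of the surgery solid torus $\nu\subset\partial W$ maps to $S^1$ with degree $\pm2$. Hence $H_*(W,\nu;\ZZ[\frac12])=0$.

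Let $m\subset S^3_1(J)$ be a meridian of $J$. Form an oriented 4-manifold $X$ by gluing $W$ to $S^3_1(J)\times[0,1]$, identifying $\nu$ with a neighborhood of $m\times\{1\}$ so that the meridian of $4_1$ matches the $0$-framed longitude of $m$. In the upper boundary of $X$, a neighborhood of $m$ has been replaced by the exterior of $4_1$. This is the satellite operation that turns $J$ into $J\#4_1$, and it preserves the Seifert framing. So $X$ is a cobordism from $S^3_1(J)$ to $S^3_1(J\#4_1)$. By excision $H_*(X,S^3_1(J);\ZZ[\frac12])=0$, and by duality the same holds for the other end.
\end{proof}

It follows that $Y_n$ bounds a $\ZZ[\frac12]$-homology ball. To study its class in $\Theta^3_\ZZ$, we recall what we need from involutive Heegaard Floer homology \cite{hm}.

Let $U$ have degree $-2$. An \emph{involutive complex} is a finitely generated, free, $\ZZ$-graded chain complex $C$ over $\FF[U]$ with a degree zero chain map $\iota$ such that $\iota^2\simeq\id$. Tensor products and duals carry the maps $\iota\otimes\iota$ and $\iota^*$. We call $C$ an \emph{$\iota$-complex} if moreover $U^{-1}H_*(C)\cong\FF[U,U^{-1}]$ as graded modules. A \emph{local map} between $\iota$-complexes is a degree zero chain map that commutes with $\iota$ up to homotopy and is an isomorphism on $U^{-1}H_*$. Two $\iota$-complexes are \emph{locally equivalent} if there are local maps in both directions. The equivalence classes form an abelian group $\mathfrak I$ under tensor product, and $Y\mapsto(CF^-(Y),\iota)$ defines a homomorphism
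\[
h\colon\Theta^3_\ZZ\to\mathfrak I
\]
by \cite[Theorem 1.8]{hmz}. We shift gradings so that $CF^-(S^3)=\FF[U]$ is generated in degree $0$.

A knot $K\subset S^3$ has a bigraded free complex $\mathit{CFK}(K)$ over $\FF[\cU,\cV]$, where $\cU$ and $\cV$ have bidegrees $(-2,0)$ and $(0,-2)$. It carries a chain map $\iota_K$ that exchanges the two variables and the two gradings. Let $\Phi$ and $\Psi$ be the formal derivatives of the differential with respect to $\cU$ and $\cV$. Let $A_0$ be the subcomplex on which the two gradings agree, viewed over $\FF[U]$ with $U=\cU\cV$. There is an analogous notion of local equivalence for these complexes \cite{zemke}.

For odd $n\ge1$, let $B_n$ be the following complex.
\[
\begin{array}{c|c|c|c}
\text{generator}&\text{bidegree}&\partial&\iota_K\\\hline
x&(0,0)&0&x+U^{n-1}e\\
a&(0,0)&\cU^nb+\cV^nc&a+x\\
b&(2n-1,-1)&\cV^ne&c\\
c&(-1,2n-1)&\cU^ne&b\\
e&(2n-2,2n-2)&0&e
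\end{array}
\]
We use three known results.
\begin{enumerate}[(F1)]
\item The complex of a connected sum is the tensor product of the complexes, with involution $(\iota_K\otimes\iota_K)(1+\Psi\otimes\Phi)$. This product respects local equivalence \cite[Theorem 1.1 and Proposition 2.6]{zemke}.
\item The class $h(S^3_1(K))$ is represented by $(A_0(\mathit{CFK}(K)),\iota_K)$, and here $\mathit{CFK}(K)$ may be replaced by any locally equivalent complex \cite[Theorem 1.6]{hhsz1}.
\item The complex of $4_1$ is $B_1$ \cite[Section 8]{hm}. For odd $n\ge3$, the complex of $J_n$ is locally equivalent to $B_n$ \cite[Section 3.2]{hhsz2}. (The case $n=3$ is tabulated in this form in \cite[Section 2]{hkps}.)
\end{enumerate}

For $n\ge1$, let $Z_n$ be the $\iota$-complex with generators $x,e,y$ in degrees $0,\,2n-2,\,-1$, and
\[
\partial y=U^ne,\quad \partial x=\partial e=0,\qquad \iota x=x+U^{n-1}e,\quad \iota e=e,\quad\iota y=y.
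\]

\begin{prop}\label{classprop}
For odd $n\ge3$, we have $h(S^3_1(J_n))=[Z_n]$ and $h(S^3_1(J_n\#4_1))=0$. Consequently $h(Y_n)=[Z_n]$.
\end{prop}

\begin{proof}
A finitely generated free graded complex over $\FF[U]$ is homotopy equivalent to a two-step free resolution of its homology. If two such complexes have homology only in even degrees, it follows that homotopy classes of degree zero chain maps between them correspond bijectively to degree zero maps on homology.

As a chain complex, $B_n$ is the sum of $\FF[\cU,\cV]x$ and the Koszul resolution of the module $\FF[\cU,\cV]/(\cU^n,\cV^n)$ generated by $e$. Thus
\[
H_*(A_0(B_n))=\FF[U]\,x\oplus(\FF[U]/U^n)\,e,\qquad \iota x=x+U^{n-1}e,\quad\iota e=e.
\]
This lies in even degrees and agrees equivariantly with $H_*(Z_n)$, which proves the first claim.

Now let $C=A_0(B_n\otimes B_1)$, and mark the generators of $B_1$ with primes. Since the Koszul summand of $B_1$ resolves $\FF$, the complex $B_n\otimes B_1$ is quasi-isomorphic to $B_n\oplus B_n/(\cU,\cV)$. The second summand contributes three copies of $\FF$ to $H_*(C)$, in degrees $0$, $0$, and $2n-2$. So $H_*(C)$ lies in even degrees, and its quotient by torsion is a copy of $\FF[U]$ generated by $xx'$. The quotient map is $\iota$-invariant. Hence it is induced by a local map $C\to\FF[U]$.

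For the other direction, consider the element
\[
z=ae'+\cU^{n-1}bc'+\cV^{n-1}cb'+U^{n-1}ea'
\]
of bidegree $(0,0)$. The eight terms of $\partial z$ cancel in pairs. As $z$ lies in the product of the Koszul summands, its homology class is torsion. Since $n$ is odd, $(\Psi\otimes\Phi)z=U^{n-1}ee'$. Therefore
\[
(1+\iota)z=xe'+U^{n-1}ex'+U^{n-1}ee'=(1+\iota)(xx').
\]
So $1\mapsto xx'+z$ is a local map $\FF[U]\to C$.
\end{proof}

This already shows that $\ker\psi$ has infinite rank.

\begin{prop}\label{indep}
The classes $[Z_n]$, $n\ge1$, are linearly independent in $\mathfrak I$. Hence the $Y_n$ generate a $\ZZ^\infty$ subgroup of $\ker\psi$.
\end{prop}

\begin{proof}
Suppose there is a nontrivial relation, and let $m$ be the least index occurring in it. After moving terms, it says that $Z_m\otimes P$ is locally equivalent to $P'$. Here $P$ and $P'$ are possibly empty tensor products of complexes $Z_n$, and all factors of $P'$ have $n>m$. Taking the coefficient of $x$ is a local map $Z_n\to\FF[U]$, so there is a local map $F\colon P'\to Z_m$.

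The class $\xi=[x\otimes\cdots\otimes x]\in H_0(P')$ is not torsion, and $(1+\iota)\xi\in U^mH_*(P')$. Thus $F_*\xi$ is $x$ or $x+U^{m-1}e$, and $(1+\iota)F_*\xi=U^{m-1}e$ lies in $U^mH_*(Z_m)=U^m\FF[U]x$. This is impossible.
\end{proof}

\section{Homomorphisms that split off the summand}\label{homs}

In this section we assume Theorem \ref{realthm}. In \cite{dhst}, the involution is remembered only modulo $U$. We will remember it modulo $U^n$ for each $n$.

For $n\ge1$, define two categories whose objects are the involutive complexes.
\begin{itemize}
\item A morphism $C\to C'$ in $\cA_n$ is a homotopy class of degree zero chain maps $C/U^n\to C'/U^n$ over $\FF[U]/U^n$ that commute with $\iota$ up to homotopy.
\item A morphism $C\to C'$ in $\cB_n$ is a homotopy class of degree zero chain maps $C\to C'$ over $\FF[U]$ whose reduction modulo $U^n$ is a morphism of $\cA_n$.
\end{itemize}
We regard complexes as given by matrices, so there are countably many. The maps $\mathrm{coev}\colon\FF[U]\to C\otimes C^*$ and $\mathrm{ev}\colon C\otimes C^*\to\FF[U]$ commute with $\iota$ up to homotopy, because $\iota^2\simeq\id$. Thus $\cA_n$ and $\cB_n$ are tensor categories. In each, the trace of an endomorphism is the trace of any matrix representing it. It has degree zero, so it lies in $\FF$. Reduction gives symmetric monoidal functors $\cA_{n+1}\to\cA_n$ and $\cB_n\to\cA_n$ that are the identity on objects, and we pull back realizations along them.

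The functor $\cR_0(C)=H_*(C/U)$ is a realization of $\cA_1$. Applying Theorem \ref{realthm} repeatedly, choose for each $n\ge1$ realizations $\cR_n$ of $\cA_n$ and $\cS_n$ of $\cB_n$, each killing the negligible morphisms of its own category, such that
\begin{equation}\label{chain}
\cS_n\le\cR_n\le\cR_{n-1}\le\cdots\le\cR_0.
\end{equation}

\begin{lem}\label{flem}
If $C$ is an $\iota$-complex, then $\cS_n(C)$ is one-dimensional. Let $f_n(C)\in\ZZ$ be its degree. If there are morphisms of $\cB_n$ in both directions between $\iota$-complexes $C$ and $C'$ that are isomorphisms on $U^{-1}H_*$, then $f_n(C)=f_n(C')$. In particular, $f_n$ defines a homomorphism $\mathfrak I\to\ZZ$.
\end{lem}

\begin{proof}
By the Hopf trace formula over the graded field $\FF[U,U^{-1}]$, the trace of an endomorphism of $C$ in $\cB_n$ is the scalar by which it acts on $U^{-1}H_*(C)$. An endomorphism that acts there by zero is therefore negligible. If $F\colon C\to C'$ and $F'\colon C'\to C$ are as in the statement, then $F'F-\id$ and $FF'-\id$ are negligible, so $\cS_n(F)$ is an isomorphism.

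We have $\mathrm{ev}\circ\mathrm{coev}=\tr(\id_C)=1$. So the previous paragraph applies to $\mathrm{coev}$ and $\mathrm{ev}$, and gives $\cS_n(C)\otimes\cS_n(C^*)\cong\cS_n(\FF[U])$. Hence $\cS_n(C)$ is one-dimensional. Its degree is additive because $\cS_n$ is monoidal.
\end{proof}

By \eqref{chain}, the following holds for every $\iota$-complex $C$ and every $m\ge1$.
\begin{equation}\label{stable}
\text{If $\cR_m(C)$ is concentrated in degree $i$, then $f_n(C)=i$ for all $n\ge m$.}
\end{equation}

\begin{lem}\label{eventual}
For each $\iota$-complex $C$, the sequence $f_n(C)$ is eventually constant.
\end{lem}

\begin{proof}
The endomorphism $p=\id-\,\mathrm{coev}\circ\mathrm{ev}$ of $C\otimes C^*$ vanishes on $U^{-1}H_*$. It is therefore nullhomotopic after inverting $U$, so $U^Np\simeq0$ for some $N\ge0$. Let $m>N$, and let $g$ be any endomorphism of $C\otimes C^*$ in $\cA_m$. Nullhomotopic maps have trace zero, so $U^N\tr(gp)=0$ in $\FF[U]/U^m$. As $\tr(gp)\in\FF$, it vanishes. Thus $p$ is negligible in $\cA_m$, and $\cR_m(C)\otimes\cR_m(C^*)$ is one-dimensional. Now apply \eqref{stable}.
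\end{proof}

\begin{lem}\label{values}
We have $f_n(Z_m)=0$ for $n<m$, and $f_n(Z_m)=-1$ for $n\ge m$.
\end{lem}

\begin{proof}
If $n<m$, then $\iota\equiv\id\pmod{U^n}$ on $Z_m$. The inclusion of $\FF[U]x$ and the projection onto it are then morphisms of $\cB_n$. So $f_n(Z_m)=0$ by Lemma \ref{flem}.

Modulo $U^m$, the differential of $Z_m$ vanishes. Thus in $\cA_m$ we have $Z_m\cong\langle x,e\rangle\oplus\langle y\rangle$, where both summands have zero differential. An endomorphism of $\langle x,e\rangle$ in $\cA_m$ commutes with the map $1+\iota$, which sends $x\mapsto U^{m-1}e$ and $e\mapsto0$. Since $U^{m-1}\ne0$ in $\FF[U]/U^m$, its two diagonal entries are equal, so its trace is zero. Hence the identity of $\langle x,e\rangle$ is negligible, and $\cR_m(Z_m)\cong\cR_m(\langle y\rangle)$. This is concentrated in degree $-1$ because $\cR_m\le\cR_0$. Now apply \eqref{stable}.
\end{proof}

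\begin{proof}[Proof of Theorem \ref{homthm}]
For $n\ge2$, set $g_n=(f_{n-1}-f_n)\circ h$. Part (a) is Lemma \ref{eventual}. Part (b) follows from Proposition \ref{classprop} and Lemma \ref{values}.

For part (c), let $X_i$ be the $\iota$-complex generated by cycles $v$ and $\iota v$ of degree zero and an element $\alpha=\iota\alpha$ with $\partial\alpha=U^i(v+\iota v)$. Dai-Stoffregen \cite[Theorems 1.1 and 1.2]{ds} proved that $h(\Theta_{SF})$ is generated by the $X_i$, $i\ge1$, and the even grading shifts of $\FF[U]$. In $\cA_1$ we have $X_i\cong\langle v,\iota v\rangle\oplus\langle\alpha\rangle$, and every endomorphism of the first summand has equal diagonal entries. So $\cR_1(X_i)$ is concentrated in the degree of $\alpha$. The value of $\cR_1$ on a shift of $\FF[U]$ is also concentrated in one degree. By \eqref{stable}, all the $f_n$ agree on $h(\Theta_{SF})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{sfcor}]
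The required balls come from Lemma \ref{coblem}. By parts (a) and (b) of Theorem \ref{homthm}, the map
\[
(g_3,g_5,g_7,\ldots)\colon\Theta^3_\ZZ\to\bigoplus_{n\ge3\text{ odd}}\ZZ
\]
is well defined and takes the $[Y_n]$ to the standard basis. Thus $\Theta^3_\ZZ$ is the direct sum of its kernel and the free abelian group on the $[Y_n]$. Restricting this map splits $\ker\psi$ in the same way. By part (c), it also descends to $\Theta^3_\ZZ/\Theta_{SF}$ and splits that group.
\end{proof}

\begin{remark}
The construction of the $g_n$ involves choices of realizations. We do not claim that their values on a general homology sphere are independent of these choices.
\end{remark}

\section{Constructing realizations that kill negligible morphisms}\label{realizations}

We now prove Theorem \ref{realthm}. Finitely many morphisms of a category are realized by finitely many tensors on one vector space. We will degenerate these tensors to a closed orbit, and pass to homology whenever they are preserved by a square-zero derivation or an involution. The main point is that when no further reduction is possible, the negligible morphisms have vanished.

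Throughout, $k$ is an algebraically closed field of characteristic two, $V$ is a finite-dimensional $k$-vector space, and $\Gamma=GL(V)$. A \emph{tensor} is an element of some $V^{a,b}=V^{\otimes a}\otimes(V^*)^{\otimes b}$. We regard linear maps between these spaces as tensors. For
\[
t=(t_1,\ldots,t_r)\in E=\bigoplus_{i=1}^rV^{a_i,b_i},
\]
let $\langle t\rangle$ be the set of tensors obtained from the $t_i$, $1\in k$, and $\id_V$ by tensor products, permutations of factors, contractions, and linear combinations. It is closed under composition of maps. It contains every $\Gamma$-invariant tensor, since by the first fundamental theorem \cite{dp} these are spanned by permutations.

We need two known lemmas. The first is the property of Steinberg modules that underlies Haboush's theorem \cite{haboush} and the splitting objects of \cite{beo,coulembier}.

\begin{lem}\label{stlem}
Suppose $V\ne0$. Given finitely many finite-dimensional rational $\Gamma$-modules $Q_i$, there is a nonzero direct summand $S$ of some $V^{\otimes d}$ such that $\Ext^1_\Gamma(S\otimes Q_i,S\otimes Q_j)=0$ for all $i,j$.
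\end{lem}

\begin{proof}
We use standard facts on good filtrations and tilting modules \cite[II.3.18, II.4, II.E]{jantzen}. Let $\rho=(\dim V-1,\ldots,1,0)$, and let $q$ be a power of $2$. The Steinberg module $\St_q=H^0((q-1)\rho)$ is simple and tilting, and it is self-dual up to a power of the determinant. For large $q$, the weights $(q-1)\rho\pm\mu$ are dominant for all weights $\mu$ of all the $Q_i$. By the tensor identity and Kempf's vanishing theorem, $\St_q\otimes Q_i$ and its dual then have good filtrations. So the $\St_q\otimes Q_i$ are tilting, and $\Ext^1$ vanishes between tilting modules.

It remains to find $\St_q$ as a summand of a tensor power. All hook lengths of the partition $\rho$ are odd, so its normalized Young symmetrizer is an idempotent with coefficients in $\ZZ_{(2)}$. It cuts out a summand $P$ of $V^{\otimes|\rho|}$ with highest weight $\rho$. Then $P^{\otimes(q-1)}$ is a tilting module with highest weight $(q-1)\rho$, so it has $\St_q$ as a summand.
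\end{proof}

The second lemma is Noether's bound, for tensors. The proof is Benson's form of Fogarty's argument \cite{fogarty}.

\begin{lem}\label{noether}
Let a group $\pi$ of odd order act on a $k$-vector space $M$. Every invariant in $M^{\otimes d}$ is a sum of permuted tensor products of invariants of degree at most $|\pi|$.
\end{lem}

\begin{proof}
Choose any $m_g\in M$ for $g\in\pi$. For each $s\in\pi$ we have $\bigotimes_{g\in\pi}(m_g-sg\,m_g)=0$, since the factor with $g=s^{-1}$ vanishes. Expand this product and sum over $s$. The result expresses $|\pi|\bigotimes_gm_g$ as a sum of permuted products $u\otimes u'$, where $u$ is an invariant of degree between $1$ and $|\pi|$. So for $d>|\pi|$, every element of $M^{\otimes d}$ is such a sum. If the element is invariant, averaging over $\pi$ makes each $u'$ invariant. The claim follows by induction on $d$.
\end{proof}

The next proposition is a characteristic two counterpart of a theorem of Schrijver \cite{schrijver} on algebras of complex tensors.

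\begin{prop}\label{fullprop}
Suppose that the orbit $\Gamma t\subset E$ is closed. Let $G$ be the scheme-theoretic stabilizer of $t$, and suppose that $G^0$ is diagonalizable and $\pi=G/G^0$ has odd order. Then $\langle t\rangle$ contains every $G$-invariant tensor.
\end{prop}

\begin{proof}
We may assume $V\neq0$. We first show that for any finite set of $G$-invariant tensors, there is a nonzero $\Gamma$-invariant idempotent $\epsilon\in\End(V^{\otimes d})$ such that $\epsilon\otimes u\in\langle t\rangle$ for each $u$ in the set.

Let $u\in V^{a,b}$ be $G$-invariant. The rule $\gamma t\mapsto\gamma u$ is a morphism on $\Gamma t\cong\Gamma/G$. Since the orbit is closed, it extends to a polynomial map $E\to V^{a,b}$, say of degree at most $\ell$. Put
\[
L=\bigoplus_{j=0}^{\ell}E^{\otimes j},\qquad \tau=\sum_{j=0}^{\ell}t^{\otimes j}\in L.
\]
Then there is a linear map $A\colon L\to V^{a,b}$ with $A(\gamma\tau)=\gamma u$ for all $\gamma\in\Gamma$. Its restriction to the span $L_0$ of $\Gamma\tau$ is equivariant. Lemma \ref{stlem} gives a summand $S=\im\epsilon$ of some $V^{\otimes d}$, the same for all $u$ in our finite set, with
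\[
\Ext^1_\Gamma(S\otimes(L/L_0),\,S\otimes V^{a,b})=0.
\]
So $\id_S\otimes A|_{L_0}$ extends equivariantly over $S\otimes L$. Extending by zero on $\ker\epsilon\otimes L$, we get an equivariant map $A'\colon V^{\otimes d}\otimes L\to V^{\otimes d}\otimes V^{a,b}$ with $A'\circ(\id\otimes\tau)=\epsilon\otimes u$. The components of $A'$ and of $\tau$ lie in $\langle t\rangle$. Hence so does $\epsilon\otimes u$, as claimed.

Now let $w$ be any $G$-invariant tensor. The group $\pi$ acts on $M=\End_{G^0}(V)$. Choose $\epsilon$ as above for the finite set consisting of $w$ and bases of $(M^{\otimes j})^\pi$ for $j\le|\pi|$, and let
\[
\Omega=\{u:\epsilon\otimes u\in\langle t\rangle\}.
\]
This set is closed under linear combinations and permutations. It is also closed under tensor products: composing the two copies of $\epsilon$ in $(\epsilon\otimes u)\otimes(\epsilon\otimes u')$ gives $\epsilon\otimes u\otimes u'$. By Lemma \ref{noether}, $\Omega$ contains $(M^{\otimes j})^\pi$ for every $j$, and in particular for $j=d$.

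Choose a basis $v_i$ of $V$ consisting of weight vectors for $G^0$. The coordinate projections $p_i$ lie in $M$. The map $\epsilon$ is nonzero and commutes with the diagonal torus of $\Gamma$. So it has a nonzero matrix entry between two monomials in the $v_i$ that differ by a permutation. Thus $\tr(\epsilon\sigma p)\neq0$ for some permutation $\sigma$ and some $p=p_{i_1}\otimes\cdots\otimes p_{i_d}$. Let $u=\sum_{g\in\pi}g\cdot p$, which lies in $\Omega$. Since $\epsilon\sigma$ commutes with $\Gamma$,
\[
\tr(\epsilon\sigma u)=|\pi|\tr(\epsilon\sigma p)\ne0.
\]
Finally $\epsilon\otimes u\otimes w\in\langle t\rangle$, and contracting the first two factors gives $\tr(\epsilon\sigma u)\,w\in\langle t\rangle$.
\end{proof}

We next treat finitely many morphisms at a time. Let $\cC$ be a tensor category with a realization $\cR$ over $k$. Fix an object $X$ and finitely many morphisms $\one\to X^{\otimes a_i}\otimes(X^*)^{\otimes b_i}$. Let $\cD$ be the category whose objects are the words in $X$ and $X^*$, and whose morphisms are the morphisms of $\cC$ generated by these, identities, symmetries, evaluations, and coevaluations, under sums, compositions, and tensor products. A realization of $\cD$ over $k$ amounts to a graded space $V$ and a tuple $t$ of degree zero tensors that satisfies every relation holding among the generators in $\cD$.

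\begin{prop}\label{finiteprop}
There is a realization $\cS$ of $\cD$ over $k$ such that:
\begin{enumerate}[(a)]
\item for each idempotent $p$ of $\cD$, the rank of $\cS(p)$ is at most that of $\cR(p)$ in each degree;
\item $\cS$ kills every morphism of $\cD$ that is negligible in $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
The restriction of $\cR$ satisfies (a). Among all realizations $(V,t)$ satisfying (a), choose one with $\dim V$ minimal. The grading defines a cocharacter $\lambda\colon\mathbb G_m\to\Gamma$ that fixes $t$. We will arrange the hypotheses of Proposition \ref{fullprop}.

\emph{Step 1: we may assume that $\Gamma t$ is closed.} Suppose it is not, and let $O$ be a closed orbit in its closure. By Kempf's theorem \cite[Theorem 3.4 and Corollary 3.5]{kempf}, there is a parabolic subgroup, containing the stabilizer of $t$ in $\Gamma(k)$, each of whose maximal tori has a cocharacter $\mu$ with $t'=\lim_{s\to0}\mu(s)t\in O$. Take a maximal torus containing the image of $\lambda$. Then $\mu$ preserves the grading, so $t'$ has degree zero. The relations of $\cD$ and the inequalities in (a) are closed conditions invariant under $\mu$. So we may replace $t$ by $t'$.

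Let $G$ be the scheme-theoretic stabilizer of $t$. Its Lie algebra $\mathfrak g\subset\End(V)$ is graded and closed under squaring. The next two steps use the construction familiar from Margolis homology and Tate cohomology.

\emph{Step 2: $G^0$ is diagonalizable.} Suppose that $D\in\mathfrak g$ is nonzero and homogeneous, with $D^2=0$. It acts on each $V^{a,b}$ by the Leibniz rule. This action has square zero, since the characteristic is two, and it commutes with all morphisms coming from $\cD$. By the K\"unneth formula, taking $\ker D/\im D$ gives a new realization of $\cD$. It satisfies (a), because the image of each idempotent is replaced by a graded subquotient. It replaces $V$ by a smaller space, contradicting minimality. So there is no such $D$.

A nonzero homogeneous element of $\mathfrak g$ of nonzero degree would be nilpotent, and repeated squaring would produce such a $D$. Hence $\mathfrak g$ lies in degree zero and has no nonzero element of square zero. Therefore $G$ has no subgroup isomorphic to $\alpha_2$. A connected affine group scheme of finite type over $k$ with no such subgroup is diagonalizable \cite[IV, \S3, 3.7]{dg}.

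\emph{Step 3: $G/G^0$ has odd order.} Otherwise, choose $g\in G(k)$ with image of order two in $G/G^0$, and let $g=g_s\sigma$ be its Jordan decomposition in $G(k)$, with $\sigma$ unipotent. The element $g^2\in G^0(k)$ is semisimple, so $\sigma^2=1$. The image of the semisimple element $g_s$ in $G/G^0$ has odd order, so $\sigma\neq1$.

For a $G$-module $Q$, set $\widehat H(Q)=\ker(1+\sigma)/\im(1+\sigma)$. Every $k[\ZZ/2]$-module is a sum of trivial and free modules, and a tensor product with a free module is free. So the natural map $\widehat H(Q)\otimes\widehat H(Q')\to\widehat H(Q\otimes Q')$ is an isomorphism, and $\widehat H$ is symmetric monoidal. To grade it, decompose $Q=\bigoplus_\chi Q_\chi$ into weight spaces for $G^0$. These are permuted by $\sigma$, and two that are exchanged form a free module. Thus
\[
\widehat H(Q)=\bigoplus_{\sigma\chi=\chi}\widehat H(Q_\chi).
\]
Since $\lambda$ takes values in $G^0$, each $Q_\chi$ lies in the single degree $\langle\chi,\lambda\rangle$. Give $\widehat H(Q_\chi)$ that degree. This grading is natural and compatible with tensor products. Applying $\widehat H$ to the $V^{a,b}$ therefore gives a realization that satisfies (a). It has smaller dimension because $\sigma\ne1$, again a contradiction.

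\emph{Step 4: (b) holds.} Let $w$ be the tensor realizing a negligible morphism. Realizations preserve traces, and $\langle t\rangle$ is spanned by images of morphisms of $\cD$. So $w$ pairs to zero with every element of $\langle t\rangle$ of the dual type. By Proposition \ref{fullprop}, it pairs to zero with every $G$-invariant tensor of that type. By Steps 2 and 3, all representations of $G$ are semisimple, so every nonzero invariant vector is detected by an invariant functional. Since $w$ is invariant, $w=0$.
\end{proof}

A compactness argument finishes the proof.

\medskip
\noindent\textbf{Theorem \ref{realthm}.} \textit{For every realization $\cR$ of a tensor category, there is a realization $\cS\le\cR$ that sends every negligible morphism to zero.}

\begin{proof}
Call the category $\cC$. After extending scalars, $\cR$ is defined over an algebraically closed field $k$. A realization consists of graded spaces $\cS(X)$, maps $\cS(f)$, and isomorphisms $\cS(X)\otimes\cS(X')\to\cS(X\otimes X')$ and $k\to\cS(\one)$. These are subject to identities, each of which involves finitely many objects and morphisms.

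Exhaust $\cC$ by finite sets $\Sigma_1\subset\Sigma_2\subset\cdots$ of objects and morphisms between them, with $\one\in\Sigma_1$. Let $X_j$ be the direct sum of the objects of $\Sigma_j$. Extension by zero turns each of the following into a morphism between tensor powers of $X_j$:
\begin{itemize}
\item the morphisms in $\Sigma_j$, and the identity of each object in $\Sigma_j$;
\item for $X,X',X\otimes X'\in\Sigma_j$, the identifications in both directions between the summand $X\otimes X'$ of $X_j^{\otimes2}$ and the summand $X\otimes X'$ of $X_j$;
\item the identifications in both directions between $X_j^{\otimes0}$ and the summand $\one$ of $X_j$.
\end{itemize}
By duality we may regard these as morphisms with source $\one$. Apply Proposition \ref{finiteprop} to the category $\cD$ that they generate. For $X\in\Sigma_j$, let $\cS^j(X)$ be the image of the realized idempotent belonging to $X$. Together with the images of the other generators, these spaces satisfy all the identities of a realization that involve only $\Sigma_j$. Moreover $\dim\cS^j(X)_i\le\dim\cR(X)_i$, and $\cS^j$ kills the negligible morphisms in $\Sigma_j$.

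Let $\cS$ be the ultraproduct of the $\cS^j$ along a nonprincipal ultrafilter. It takes values in graded vector spaces over the corresponding ultrapower of $k$. For each $X$, the dimension bounds are independent of $j$. So they pass to $\cS(X)$, and the ultraproduct commutes with tensor products. Each required identity, including the vanishing of each negligible morphism, holds for all large $j$ and hence holds for $\cS$.
\end{proof}

\end{document}
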